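\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\GG}{\mathbf G}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\EE}{\mathbf E}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\hb}{{\rm H}_{\rm b}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\ray}{\mathrm{ray}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\se}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\widetilde}
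\begin{document}
\title[Bounded cohomology above twice the rank]{On the bounded cohomology of simple groups\\ above twice the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simple group of rank $r\geq2$ over a local field of characteristic zero. Monod proved that its bounded cohomology vanishes below degree $2r$ for unitary representations without invariant vectors. We show that in every degree above $2r$ it is infinite-dimensional and non-Hausdorff for every non-trivial unitary representation that is trivial on the centre. Exceptions can occur only in types $A$ and $C$, where an irreducible exception must be a minimal representation. We also show that exceptions exist.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}
\subsection{Motivation}
The ordinary continuous cohomology of a simple group with irreducible unitary coefficients is very sparse. It is finite-dimensional, it stops at the dimension of the symmetric space or building, and it is zero for all but finitely many representations~\cite{BW}. These were listed by Vogan--Zuckerman~\cite{VZ} for Lie groups. For $p$-adic groups, Casselman~\cite{Ca} showed that only the trivial and the Steinberg representation remain.

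Monod~\cite{M2} established the first half of a corresponding picture in bounded cohomology: without invariant vectors, there is nothing below twice the rank. He also observed that the classical sources of finiteness and of dimension bounds are not available. This leaves the second half open: \emph{which unitary representations have non-zero bounded cohomology, and in which degrees?}

In rank one, Burger--Monod~\cite{BM} treated $\SL_2(\RR)$ in degree two, and Zhao~\cite{Zh} treated the automorphism group of a regular tree in all degrees. For non-trivial irreducible representations in higher rank, the only classes that we know of in the literature are ordinary classes which turn out to be bounded (see~\cite{Wa}). They concern finitely many representations and finitely many degrees. Trivial coefficients are better understood: bounded cohomology vanishes in positive degrees for $p$-adic groups~\cite{M3}, and for Lie groups it maps onto ordinary cohomology, not always injectively~\cite{KRS1,KRS2}. Finally, Monod--Zhou~\cite{MZ} proved that a non-amenable group has non-zero bounded cohomology in every degree for \emph{some} dual module. Their modules are $L^\infty$-spaces induced from a free group, and the result does not apply to a prescribed representation.

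\subsection{Simple groups}
Throughout, $k$ is a local field of characteristic zero, Archimedean or not, and $G=\GG(k)$, where $\GG$ is a connected, simply connected, almost simple, split $k$-group of rank $r\geq2$. Unitary representations are continuous and separable. We write $\hb$ for continuous bounded cohomology. If $Z$ is the centre of $G$, then $\hb^\bullet(G;V)=\hb^\bullet(G;V^Z)$, so one may assume that $Z$ acts trivially.

\begin{theorem}\label{thm:main}
Let $V$ be a unitary representation on which $Z$ acts trivially and $G$ does not. If $\GG$ is $\SL_{r+1}$ or $\mathbf{Sp}_{2r}$, assume that the wave front set of $V$ contains a nilpotent matrix of rank at least two. Then
$$\hb^n(G;V)\neq0\kern1cm\text{for all \ $n>2r$.}$$
More precisely, each of these spaces is non-Hausdorff, and its Hausdorff quotient contains an isomorphic copy of $\ell^\infty/c_0$.
\end{theorem}

The wave front set is recalled in Section~\ref{sec:wf}. For irreducible $V$ it is a union of nilpotent orbits, so the extra assumption only rules out the \emph{minimal} representations. The theorem applies, for instance, to the Steinberg representation of $\SL_3(\QQ_p)$ and to the spherical unitary principal series of $\SL_3(\RR)$. Outside types $A$ and $C$, we obtain the complete bounded counterpart of the lists of Vogan--Zuckerman and Casselman.

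\begin{corollary}
Suppose that $\GG$ is not $\SL_{r+1}$ or $\mathbf{Sp}_{2r}$. A non-trivial irreducible unitary representation $V$ has non-zero bounded cohomology if and only if its central character is trivial. In that case $\hb^n(G;V)$ is zero for $n<2r$ and infinite-dimensional for $n>2r$.
\end{corollary}

The vanishing part is Theorem~1.1 of~\cite{M2}. The extra assumption in Theorem~\ref{thm:main} cannot be dropped:

\begin{proposition}\label{prop:minimal}
Let $k$ be non-Archimedean and let $d\geq2$ be such that every unit of the ring of integers is a $d$-th power (e.g.\ $k=\QQ_2$ and $d$ odd). Then $\hb^n\big(\SL_d(k);L^2(\PP^{d-1}(k))\big)=0$ for all $n$.
\end{proposition}

We do not decide the single degree $n=2r$. Nor do we treat all minimal representations, non-split groups or positive characteristic.

\subsection{Lattices}
The rigidity theorems of~\cite{M2} for S-arithmetic groups and for groups over global fields single out the representations that extend to an ambient group. Those coming from a local factor as above do carry cohomology.

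\begin{corollary}
Let $G$ and $V$ be as in Theorem~\ref{thm:main} and let $\Gamma$ be a lattice in $G\times H$, where $H$ is any locally compact second countable group. Then the conclusions of the theorem hold for $\hb^n(\Gamma;V)$.
\end{corollary}

Indeed, inflation to $G\times H$ has a continuous left inverse, and so does restriction to a lattice~\cite[8.6.2]{M1}.

\subsection{Comments on the proofs}
We construct bounded $(n-1)$-cochains $b$ such that $db$ has norm at most a fixed constant, whereas every primitive of $db$ is very large. There are three ingredients.

The first (Section~\ref{sec:flat}) shows that it is enough to define $b$ on tuples lying near a flat, and only up to small errors. This is a coarse version, valid also for symmetric spaces, of Monod's flatmate theorem for buildings~\cite{M3}, which originates in~\cite{BuM}.

The second (Section~\ref{sec:step}) is finite combinatorics. It produces many scalar cochains with very large primitives in an $\ell^2$-sense. The degree is raised one unit at a time by recording the scales of the mutual distances in a tuple. This is modelled on the Erd\H os--Hajnal stepping-up lemma of Ramsey theory~\cite{GRS}.

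The third (Section~\ref{sec:vectors}) supplies, inside the given representation, vectors that oscillate at frequency about $e^L$ along the root groups, for arbitrarily large $L$. Such a vector can serve as the value of a cochain on tuples that spread beyond distance $L$ in all directions, and it is almost orthogonal to the values of \emph{any} smoothed cochain on tuples in certain half-spaces. This accounts for $2r$ of the degrees. We use Howe's wave front set~\cite{Ho,He} and localised vectors in the spirit of Nelson--Venkatesh~\cite{NV}.

The ingredients are combined in Section~\ref{sec:proof}.

\section{Flat tuples}\label{sec:flat}
\subsection{Notation}
Let $T$ be the group of $k$-points of a split maximal torus, $N$ its normaliser, $W=N/T$, and $\ft\se\fg$ the Lie algebras. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, $E_\alpha$ the root vectors of a Chevalley basis, $u_\alpha(s)=\exp(sE_\alpha)$, and $U^\pm$ the standard maximal unipotent subgroups.

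Let $X$ be the symmetric space or building of $G$ and $\fa\se X$ the standard flat, viewed as a Euclidean vector space. Its origin $o$ has a stabiliser $K$ containing representatives $\dot w$ of $W$. An element $t\in T$ translates $\fa$ by the vector $\log t$ determined by $\alpha(\log t)=\log|\alpha(t)|$. The kernel $M$ of $\log$ is compact. Its image $\Lambda$ is $\fa$ or a lattice; it has a Haar measure $da$ and acts on $V^M$. We scale the metric so that $|\alpha(a)|\leq|a|$ for all roots, and denote by $\omega_i\in\fa$ the basis dual to the $\alpha_i$. Conjugating by $T$ gives
\begin{equation}\label{eq:move}
d(u_\alpha(s)a,a)\leq C|s|e^{-\alpha(a)}\kern1cm(a\in\Lambda).
\end{equation}
The letter $C$ always denotes constants depending at most on $G$, $V$, the degree $n$ and, in this section, a flatness parameter $R$.

Bounded cohomology is computed by the bounded continuous equivariant maps $G^{j+1}\to V$. Fix a smooth left $K$-invariant probability density on $G$ supported in $\{h:d(ho,o)\leq1\}$. For a bounded Borel equivariant cochain $c$, let $Sc(g_0,\ldots,g_j)$ be the average of $c(g_0h_0,\ldots,g_jh_j)$ over independent $h_i$ with this density. Then $S$ commutes with $d$. Moreover $Sc$ descends to tuples in $Go\se X$ and is $C\|c\|$-Lipschitz there. In particular, it can be evaluated on tuples in $\Lambda$.

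\subsection{Reduction to flat tuples}
\begin{definition}
An \emph{$R$-chart} for $(g_0,\ldots,g_j)\in G^{j+1}$ is a pair $(g,\sigma)$, with $g\in G$ and $\sigma=(a_0,\ldots,a_j)\in\Lambda^{j+1}$, such that $d(g_io,ga_i)<R$ for all $i$. A tuple is \emph{$R$-flat} if it has an $R$-chart. We use the same words for tuples in $X$.
\end{definition}

\begin{proposition}\label{prop:flat}
For every $n$ there are $R\geq3$ and a $G$-equivariant chain map $\Pi$ on chains of tuples in $G$, in degrees $\leq n$, with the following properties. It fixes all $3$-flat tuples, and the image of any tuple is a signed sum of at most $C$ tuples which are $R$-flat and depend on it in a Borel way.
\end{proposition}

Call a subset of $X$ \emph{$R$-vertical} if it lies in the $R$-neighbourhood of $u\fa$ for some $u\in U^+$. The flats $u\fa$ are those containing the dominant chamber $c_0$ at infinity; they cover $X$.

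\begin{lemma}\label{lem:cut}
Every flat $g\fa$ contains an arrangement of at most $C$ affine hyperplanes whose closed cells are $C$-vertical.
\end{lemma}

\begin{proof}
We use induction on the gallery distance from $c_0$ to the chambers at infinity of the flat, which is at most $|W|$. Suppose it is positive. We may assume that it is realised by $gc_0$. A closer chamber has the form $c=gu_\alpha(s)\dot w_\alpha c_0$, with $\alpha$ simple and $s\neq0$. By a computation in $\SL_2$, also $c=gu_{-\alpha}(s')c_0$ with $s'=\pm1/s$. Thus the flats $gu_\alpha(s)\fa$ and $gu_{-\alpha}(s')\fa$ both contain $c$. By~\eqref{eq:move}, $u_\alpha(s)$ has bounded displacement on $\{\alpha\geq\log|s|\}$, and $u_{-\alpha}(s')$ has bounded displacement on $\{\alpha\leq\log|s|\}$. Cut along $\alpha=\log|s|$ and apply the induction hypothesis to the two new flats.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
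We first construct, for any given $R$, a non-equivariant operator $h$ on the augmented complex of $R$-flat tuples in $X$, in degrees $\leq n$. It will satisfy $\partial h+h\partial=\mathrm{Id}$ and send each tuple to a signed sum of at most $C$ tuples that are $C$-flat.

For an $R$-flat tuple $\mathbf x$, let $f_{\mathbf x}:\Delta^j\to X$ be the iterated geodesic cone. These maps are compatible with faces. By convexity of the metric, $f_{\mathbf x}$ is within $R$ of an affine map into a flat. By Lemma~\ref{lem:cut}, boundedly many affine functions cut $\Delta^j$ into cells with $R'$-vertical images, where $R'$ depends only on $R$. Call an affine simplex in $\Delta^j$ \emph{good} if the image of its convex hull is $R'$-vertical.

Given an affine function, perform barycentric subdivision of affine simplices, choosing the centre of a simplex in the zero set whenever its hull meets that set. Every resulting simplex lies on one side of the zero set. Composing these operators for our functions, we obtain a chain map $D$ whose values consist of good simplices. We also have the usual homotopy $H$, with $\partial H+H\partial=D-\mathrm{Id}$, which stays inside the hull of each simplex. Define affine chains $s_{\mathbf x}$ in $\Delta^j$ inductively, starting from the points, by
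$$z=\sum_i(-1)^is_{\partial_i\mathbf x},\kern1cm s_{\mathbf x}=D(\text{cone on }z)-Hz.$$
Then $\partial s_{\mathbf x}=z$, and $s_{\mathbf x}$ consists of boundedly many good simplices. Applying $f_{\mathbf x}$ to their vertices gives a chain map with values in $R'$-vertical tuples. Coning inside $\Delta^j$ shows that it is homotopic to the identity through boundedly many $C$-flat tuples.

Next, fix an interior point $\zeta$ of $c_0$. The ray from any $x\in X$ to $\zeta$ converges to $\fa$; choose on it a point $x^+$ within distance $1$ of $\fa$. The distance to any flat $u\fa$ is non-increasing along such rays. Hence the prism between an $R'$-vertical tuple $\mathbf x$ and $\mathbf x^+$ consists of $R'$-vertical tuples. Finally, the tuples $\mathbf x^+$ can be coned to $o$. These three homotopies together give $h$.

To pass to $G$, choose a Borel map $\mathsf p:G\to X$ with countable image, at bounded distance from $g\mapsto go$, and a coarse inverse $\mathsf q$. Adding to $\mathsf qh\mathsf p$ the prism between $\mathrm{Id}$ and $\mathsf{qp}$, we get a \emph{Borel} operator $h$ with the same properties for tuples in $G$.

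Now define $\Pi$ by induction on the degree. It fixes the $3$-flat tuples, which include all points. For any other tuple $\mathbf g$ with first entry $1$, set $\Pi\mathbf g=h\Pi\partial\mathbf g$, using the operator $h$ for the flatness constant of the previous degree. Extend by equivariance.
\end{proof}

\subsection{Changing the chart}
Say that $a\in\Lambda$ is \emph{$L$-deep} in $\sigma=(a_0,\ldots,a_j)$ if $\min_i\alpha(a_i-a)\leq-2L$ for every root $\alpha$. Seen from a deep point, charts are almost unique.

\begin{lemma}\label{lem:chart}
Let $L$ be large in terms of $R$. Let $(g,\sigma)$ and $(g',\sigma')$ be $R$-charts of the same tuple, and suppose that $\sigma$ has an $L$-deep point. Then $g'=gu\mathsf n$ with $\mathsf n\in N$, where
\begin{itemize}
\item[(i)] corresponding entries of $\mathsf n\sigma'$ and $\sigma$ are at distance at most $C$;
\item[(ii)] whenever $\log t$ is $L$-deep in $\sigma$, one has $t^{-1}ut=\prod_\alpha u_\alpha(s_\alpha)$ with $|s_\alpha|\leq Ce^{-2L}$.
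\end{itemize}
\end{lemma}

\begin{proof}
Let $h=g^{-1}g'$ and let $t_i,t_i'\in T$ lift the entries of $\sigma,\sigma'$. The elements $t_i^{-1}ht_i'$ lie in a fixed compact set. Fix a regular $H\in\ft$. As $t_i'$ fixes $H$, the vectors $\Ad(t_i^{-1}h)H$ are bounded. Therefore, if $\log t$ is deep, the root coordinates of $\Ad(t^{-1}h)H$ are at most $Ce^{-2L}$. Its $\ft$-component is bounded and independent of $t$.

The orbit of $H$ is closed and meets $\ft$ transversally, in $WH$. By the inverse function theorem,
$$\Ad(t^{-1}h)H=\Ad(u_t\dot w)H,\kern8mm u_t=\prod_{\alpha<0}u_\alpha(s_\alpha)\prod_{\alpha>0}u_\alpha(s_\alpha),\kern5mm|s_\alpha|\leq Ce^{-2L}.$$
Here $w$ is determined by the $\ft$-component and so does not depend on $t$. Thus $h\dot w^{-1}\in(tu_tt^{-1})T$. By uniqueness of the factorisation in $U^-U^+T$, the element $u=tu_tt^{-1}$ does not depend on $t$ either. This proves~(ii), with $\mathsf n=u^{-1}h$.

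Write $t_i^{-1}\mathsf nt_i'=t_i''\dot w$. Then $(t_i^{-1}ut_i)t_i''$ is bounded. Its diagonal matrix coefficient at $E_\alpha$ is $\alpha(t_i'')$ times that of $u_t$, and the latter is close to $1$. Hence all $|\alpha(t_i'')|$ are bounded, which is~(i).
\end{proof}

\section{Stepping up}\label{sec:step}
In this section we use alternating functions and oriented chains, with the augmented differentials. Thus a function of no variable is a number, its coboundary is the corresponding constant function, and the boundary of a point is the empty tuple.

\subsection{Combs}
Let $\Sigma$ be a finite totally ordered set of \emph{scales}. Let $\Omega$ be a set with a symmetric map $\delta:\Omega^2\to\Sigma$ taking the least value on the diagonal. A tuple $(x_0,\ldots,x_p)$ is a \emph{comb} with scales $\tau_1<\cdots<\tau_p$ if $\delta(x_a,x_b)=\tau_b$ for all $a<b$. The order of its entries is determined up to exchanging $x_0$ and $x_1$, and its subtuples are combs.

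Given a function $\chi$ on $\Omega$ and an alternating function $f$ on $\Sigma^p$, define an alternating function on $\Omega^{p+1}$ by
$$[\chi,f](x_0,\ldots,x_p)=\big(\chi(x_0)-\chi(x_1)\big)f(\tau_1,\ldots,\tau_p)$$
on combs, and by zero on tuples that cannot be reordered into a comb. For $p=0$, set $[\chi,f](x_0)=\chi(x_0)f$.

\begin{lemma}\label{lem:comb}
We have $d[\chi,f]=-[\chi,df]$ on every tuple on which $\delta$ satisfies the ultrametric inequality.
\end{lemma}

\begin{proof}
The case $p=0$ is immediate; let $p\geq1$. On a comb, the faces omitting $x_0$ and $x_1$ together contribute $-(\chi(x_0)-\chi(x_1))f(\tau_2,\ldots,\tau_{p+1})$, while omitting $x_a$ for $a\geq2$ amounts to omitting $\tau_a$. This gives the formula.

It remains to see that $d[\chi,f]$ vanishes on a tuple that is not a comb in any order. We may assume that it consists of a comb $(x_0,\ldots,x_p)$ and one more point $x$. If $\delta(x,x_0)$ is not among the $\tau_b$, or if $\delta(x,x_1)<\tau_1$, then the whole tuple is a comb. This leaves two cases.

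If $\delta(x,x_0)=\delta(x,x_1)=\tau_1$, only the faces omitting one of $x,x_0,x_1$ are combs. They have the same scales, and the three differences of $\chi$ cancel.

If $\delta(x,x_0)=\tau_b$ with $b\geq2$, then $x$ and $x_b$ have the same distances to all other entries, so the faces omitting them cancel. A face containing $x$, $x_b$ and two of $x_0,\ldots,x_{b-1}$ is not a comb, because the diameter of these four points is attained on two disjoint pairs. There remain, when $b=2$, the faces omitting $x_0$ and $x_1$. If these are combs, their first pair is $\{x,x_2\}$, and they cancel too.
\end{proof}

\subsection{Systems of intervals}
\begin{proposition}\label{prop:system}
Let $p\geq0$ and $\eps>0$. There are a finite totally ordered set $\Sigma$ and a finite family, indexed by $\nu$, of intervals $I_\nu=[\nu^-,\nu^+]\se\Sigma$ with $\nu^-<\nu^+$, of alternating functions $f_\nu:\Sigma^p\to\RR$, and of real chains $y_\nu=\sum_\tau y_\nu(\tau)\tau$ on the increasing $(p+1)$-tuples strictly between $\nu^-$ and $\nu^+$, such that
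\begin{itemize}
\item[(a)] $\sum_{\nu:\,\tau\se I_\nu}|df_\nu(\tau)|\leq2^p$ for every $\tau\in\Sigma^{p+1}$;
\item[(b)] $\sum_\nu\|y_\nu\|_1\leq1$ and $\sum_\nu df_\nu(y_\nu)=1$;
\item[(c)] $\sum_\tau\big(\sum_\nu|\partial y_\nu(\tau)|^2\big)^{1/2}\leq\eps$, the sum being over increasing $p$-tuples.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to find chains supported in possibly degenerate closed intervals $I_\nu$. Indeed, one can then replace $\Sigma$ by $\Sigma\times\{-1,0,1\}$ with the lexicographic order, pull back $I_\nu$ and $f_\nu$, and place $y_\nu$ on $\Sigma\times\{0\}$.

For $p=0$, take $\Sigma=\{1,\ldots,J\}$ with $J\geq\eps^{-2}$, and $I_\nu=\{\nu\}$, $f_\nu=1$, $y_\nu=\frac1J(\nu)$.

Given the data for $p$, let $\Sigma'=\{\pm1\}^\Sigma$ and let $\delta(x,x')$ be the largest coordinate where $x$ and $x'$ differ. Order $\Sigma'$ by comparing that coordinate. The new indices are the pairs $(\nu,D)$, where $D\se\Sigma'$ is an interval obtained by fixing all coordinates above $\nu^+$. Put $\chi_\nu(x)=x(\nu^-)$ and
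$$I'_{\nu,D}=D,\kern1cm f'_{\nu,D}=-[\chi_\nu,f_\nu].$$
By Lemma~\ref{lem:comb}, $df'_{\nu,D}=[\chi_\nu,df_\nu]$. On tuples in $D$, this vanishes except on combs with scales in $I_\nu$. Since a tuple lies in at most one $D$ for each $\nu$, property~(a) follows.

Choose $x_*\in\Sigma'$ uniformly at random. Then choose independently, for each $j\in\Sigma$, a uniform point $x_j\neq x_*$ with $\delta(x_*,x_j)=j$. For increasing $\tau$, the tuple $x^\tau=(x_*,x_{\tau_1},x_{\tau_2},\ldots)$ is a comb with scales $\tau$. Set
$$y'_{\nu,D}=\sum_\tau y_\nu(\tau)\,\EE\big(\chi_\nu(x_*)1_D(x_*)\,x^\tau\big).$$
As $\tau_1>\nu^-$, the sign $\chi_\nu(x_*)$ is independent of the family consisting of $1_D(x_*)$ and all $x_{\tau_a}$. In particular $\EE\,\chi_\nu(x_*)(\chi_\nu(x_*)-\chi_\nu(x_{\tau_1}))=1$, which gives~(b). For the same reason, the face omitting $x_*$ does not contribute to the boundary, so that
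$$\partial y'_{\nu,D}=-\sum_\tau\partial y_\nu(\tau)\,\EE\big(\chi_\nu(x_*)1_D(x_*)\,x^\tau\big).$$
Property~(c) now follows from the triangle inequality.
\end{proof}

\section{Vectors of high frequency}\label{sec:vectors}
Fix a non-trivial character $\psi$ of $k$ and identify $y\in k$ with the character $s\mapsto\psi(sy)$. Every vector then has a spectral measure on $k$ for each group $u_\alpha(k)$. A quantity depending on $L$ is \emph{negligible} if it is $O(e^{-AL})$ for every $A$. The following is all that we need to know about $V$.

\begin{proposition}\label{prop:vectors}
Let $V$ be as in Theorem~\ref{thm:main}. There is a sequence $\mathcal L$ of numbers $L\to\infty$ and there are vectors $v_L\in V^M$ of norm at most $C$ such that, up to uniformly negligible errors,
\begin{itemize}
\item[(i)] the $u_\alpha$-spectrum of $v_L$ lies in $\{|y|\leq Ce^L\}$ for every root $\alpha$, and in $\{|y|\geq e^L/C\}$ for $\alpha=\pm\alpha_i$;
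\item[(ii)] $\langle av_L,v_L\rangle=0$ for $|a|>C$, and $\int_{|a|\leq C}\langle av_L,v_L\rangle\,da=1$.
\end{itemize}
\end{proposition}

\subsection{The wave front set}\label{sec:wf}
Denote the representation by $\pi$ and identify $\fg$ with its dual by the Killing form. For $\rho$ smooth with small support around $0\in\fg$, put
$$\pi_\rho(\xi)=\int_\fg\rho(Y)\psi(-\xi(Y))\pi(\exp Y)\,dY.$$
A point $\xi\neq0$ lies \emph{outside} $\WF(V)$ if there are neighbourhoods $\mathcal U$ of $\xi$ and $\mathcal V$ of $0$ such that, for all $\rho$ supported in $\mathcal V$, the norm $\|\pi_\rho(\lambda\xi')\|$ decays faster than any power of $|\lambda|$ as $\lambda\to\infty$ in $k$, uniformly for $\xi'\in\mathcal U$. This is the wave front set of~\cite{Ho,He}, saturated under $k^\times$. It is closed in $\fg\setminus\{0\}$ and invariant under $G$ and $k^\times$.

It is not empty. Otherwise, by compactness and Fourier inversion, $\pi$ would be norm-continuous. Since $u_\alpha(s)$ has conjugates tending to $1$, all root groups would then act trivially, and they generate $G$.

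\begin{lemma}\label{lem:xi}
There is $\xi\in\WF(V)$ of the form $\sum_\alpha\xi_\alpha E_\alpha$ (no component in $\ft$) with $\xi_{\pm\alpha_i}\neq0$ for all $i$.
\end{lemma}

\begin{proof}
Call a connected set $I$ of simple roots \emph{good} if $\WF(V)$ contains an element $\sum\xi_\beta E_\beta$, with $\beta$ in the span of $I$, such that $\xi_{\pm\beta}\neq0$ for all $\beta\in I$.

Suppose that $I$ is good and that the simple root $\gamma\notin I$ is adjacent to $\alpha\in I$. Let $G'$ be the simple subgroup attached to $I\cup\{\gamma\}$, with Cartan subalgebra $\ft'\se\ft$, and let $\xi'=\Ad(u_{\gamma+\alpha}(1))\xi$. This element has no $\ft$-component and has the same coordinates as $\xi$ in the span of $I$. Moreover $\xi'_\gamma\neq0$ and $\xi'_{\gamma+\alpha}=0$. The map $G'\to\ft'$ sending $g$ to the $\ft$-component of $\Ad(g)\xi'$ is a submersion at $1$, because $\xi'_\beta\neq0$ for all $\beta\in I\cup\{\gamma\}$. Its differential kills $E_{-\gamma-\alpha}$. In that direction, the coordinate of index $-\gamma$ has non-zero derivative, since $\xi'_\alpha\neq0$. Moving slightly within the fibre shows that $I\cup\{\gamma\}$ is good. It therefore suffices to find one non-empty good set.

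\emph{Types other than $A$ and $C$.} Let $\theta$ be the highest root. Some $\xi\in\WF(V)$ has $\xi_\theta\neq0$. Taking limits of $\theta(t)^{-1}\Ad(t)\xi$, we see that $\WF(V)$ contains $E_\theta$, hence all long root vectors.

In type $G_2$, grade $\fg$ by the coroot of $\theta$. The parts of degree $\pm1$ are spaces of binary cubics, and the derived algebra of the part of degree $0$ is the space of binary quadrics. The monomials are root vectors, except for $xy\in\ft$. For a cubic $P$ of degree $1$, the components of $\exp(\mathrm{ad}\,P)E_{-\theta}$ in degrees $-1,0,1$ are non-zero multiples of $P$, of its Hessian and of its cubic covariant. For $P=(x+y)^3+2(x-y)^3$, the last two are proportional to $x^2-y^2$ and $(x+y)^3-2(x-y)^3$. This element is as required.

In the other types the diagram contains $B_3$ or $D_4$. The corresponding subalgebra contains the folded $G_2$, whose long simple root vectors are those of the middle node and whose short ones are sums, with non-zero coefficients, over the outer nodes. The element just found shows that this subdiagram is good.

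\emph{Type $A$.} Since the conclusion is invariant under diagonal conjugation, we may argue with $\GL_{r+1}(k)$-classes. For $r=2$, use the regular nilpotent matrix $\left(\begin{smallmatrix}0&1&0\\1&0&1\\0&-1&0\end{smallmatrix}\right)$. For $r\geq3$, the closure of our nilpotent class contains the square-zero matrices of rank two. Choose pairwise independent $z_1,\ldots,z_4\in k^2$. There is a relation $\sum c_jz_j^2=0$ in $\mathrm{Sym}^2k^2$ with all $c_j\neq0$. The $4\times4$ matrix $(c_j\det(z_i,z_j))$ has rank two and square zero, and shows that $A_3$ is good.

\emph{Type $C$.} View $\fg$ as $\mathrm{Sym}^2k^{2r}$. A quadratic form of rank $\geq2$ is non-degenerate on some plane that is isotropic for the symplectic form: take a generic vector and complete it inside its symplectic orthogonal, where the rank is still $\geq2$. Contracting by the torus and rescaling, we find $a\ell_1^2+b\ell_2^2\in\WF(V)$, where $ab\neq0$ and $\ell_1,\ell_2$ span an isotropic plane. By Witt's theorem, any such pair $\ell_1,\ell_2$ can be used. Choose two orthogonal bases $(z_1,z_1')$, $(z_2,z_2')$ for the form $\mathrm{diag}(a,b)$ on $k^2$, spanning four distinct lines and having opposite determinants. Use these four vectors as the coordinates of $(\ell_1,\ell_2)$ along the last two hyperbolic pairs. The coefficients of $a\ell_1^2+b\ell_2^2$ are given by their inner products, so $C_2$ is good.
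\end{proof}

\subsection{Localised vectors}
We use the principle of non-stationary phase: an integral $\int\rho(s)\psi(\mu\phi(s))\,ds$, with $\rho$ a test function and $\phi$ analytic with $\phi'\neq0$ on its support, decays faster than any power of $|\mu|$, uniformly in compact families. In the $p$-adic case it is eventually zero~\cite{He}.

\begin{proof}[Proof of Proposition~\ref{prop:vectors}]
We may assume $V^G=0$; by the Howe--Moore theorem, root groups then have no fixed vectors. Let $\xi$ be as in Lemma~\ref{lem:xi}. We consider vectors depending on a sequence $\lambda\to\infty$ in $k$, and put $L=\log|\lambda|$. Fix a small ball $\mathcal B$ around $0$ in $\fg$. Say that $v$ is \emph{$\eps$-localised} if, uniformly in $Y\in\mathcal B$ and up to a negligible error, its spectrum for $s\mapsto\exp(sY)$ lies in
$$\{y:|y-\lambda\xi(Y)|\leq\eps|\lambda|\}.$$
(In the $p$-adic case $s$ is integral, and $y$ has a bounded ambiguity which does not matter.) If $g$ is $C\eps$-close to $1$, then $gv$ is $C'\eps$-localised. So is any superposition of such vectors whose total weight is polynomial in $|\lambda|$. The constants $C,C'$ do not depend on $\eps$, which we fix sufficiently small.

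\emph{Step 1: there are $\eps$-localised unit vectors.} By definition of $\WF(V)$, there are $\rho$ of arbitrarily small support, a sequence $\lambda$, and points $\xi'=\xi'_\lambda$ arbitrarily close to $\xi$ such that $\|\pi_\rho(\lambda\xi')\|$ exceeds a fixed negative power of $|\lambda|$. Let $v$ be the normalised image of a unit vector that nearly attains this norm. Write $\pi_\rho(\lambda\xi')=\pi(\varphi)$ for a function $\varphi$ on $G$, and fix a non-zero test function $f$ supported near $0\in k$. The operator $\int f(s)\psi(-sy)\pi(\exp sY)\pi(\varphi)\,ds$ is given by the function
$$g\longmapsto\int f(s)\psi(-sy)\varphi(\exp(-sY)g)\,ds.$$
The derivative of the phase is within $\eps|\lambda|/4$ of $\lambda\xi(Y)-y$. So when $|y-\lambda\xi(Y)|>\eps|\lambda|/2$, this operator decays faster than any power of $|y|+|\lambda|$. Integrating its squared norm over these $y$ shows that $v$ is $\eps$-localised.

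Any $C\eps$-localised vector satisfies~(i). Since $t\in T$ multiplies the $u_\alpha$-spectrum by $\alpha(t)^{-1}$, property~(i) implies that $\langle tv,v\rangle$ is uniformly negligible outside a fixed compact subset of $T$.

\emph{Step 2: choice of a character.} Let $\varphi_0$ be a real, symmetric, $M$-invariant test function on $T$ equal to $1$ on that compact set. For $\eta\in\widehat T$, put
$$D(\eta)=\int_T\varphi_0(t)\overline{\eta(t)}\langle tv,v\rangle\,dt.$$
This function is real and has integral $1$. It is the convolution of $\widehat{\varphi_0}$ with the $T$-spectral measure of $v$. Define $d\eta$ by $\eta(\exp H)=\psi(d\eta(H))$ on $\ft\cap\mathcal B$. As $\xi$ vanishes on $\ft$, the function $D$ is negligible outside $\{|d\eta|\leq C\eps|\lambda|\}$, both pointwise and in $L^1$. This set has polynomial measure. Hence the maximum $D_0$ of $D$ exceeds a fixed negative power of $|\lambda|$, and is attained at some $\eta$ with $|d\eta|\leq C\eps|\lambda|$. Since $Z\se M$ acts trivially, $\eta$ is trivial on $Z$.

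\emph{Step 3: moving $\eta$ to the trivial character.} The simple roots embed $T/Z$ as an open subgroup of $(k^\times)^r$. Thus $\overline\eta=\prod_i\eta_i\circ\alpha_i$ for unitary characters $\eta_i$ of $k^\times$ with $|d\eta_i|\leq C\eps|\lambda|$. Let $O_i$ be the unitary operator $\eta_i(y)$ in the functional calculus of $u_{\alpha_i}(k)$. Then $tO_it^{-1}=\eta_i(\alpha_i(t))O_i$. Therefore $v'=O_1\cdots O_rv$ satisfies
$$\langle tv',v'\rangle=\overline{\eta(t)}\langle tv,v\rangle.$$
On vectors satisfying~(i), we may replace $\eta_i(y)$ by $h(y/\lambda)\eta_i(y)$, for a fixed test function $h$ on $k^\times$, at a negligible cost. The resulting operator is $\int m(s)\pi(u_{\alpha_i}(s))\,ds$, where
$$m(s)=\int h(y/\lambda)\eta_i(y)\psi(-sy)\,dy.$$
The function $m$ is polynomially bounded in $|\lambda|$. By non-stationary phase, the integral of $|m|$ over $|s|\geq C\eps$ is negligible. Applying this $r$ times, we see that $v'$ is $C\eps$-localised and so satisfies~(i).

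\emph{Step 4: averaging.} Let $v''=\int_T\varphi_1(t)\,tv'\,dt$, where $\varphi_1\geq0$ is a fixed $M$-invariant test function of integral $1$. This vector is $M$-invariant and satisfies~(i), hence also the first part of~(ii). Up to negligible errors, $\int_{|a|\leq C}\langle av'',v''\rangle\,da=D_0$, and $\|v''\|^2\leq\|\varphi_1\|_2^2D_0$ by Parseval's formula. Take $v_L=D_0^{-1/2}v''$.
\end{proof}

\section{Non-vanishing}\label{sec:proof}
Fix $n>2r$, let $R$ and $\Pi$ be given by Proposition~\ref{prop:flat}, and set $p=n-2r-1$. Fix $\eps>0$ and a system as in Proposition~\ref{prop:system}, with $\Sigma=\{1,\ldots,m\}$. Choose unit vectors $\vartheta_\nu\in\fa$, orthogonal to no $\omega_i$, such that the vectors $w\vartheta_\nu$ are distinct for distinct pairs $(w,\nu)$. Finally, choose $L_1,\ldots,L_m\in\mathcal L$ with $L_{j+1}\geq L_j^{10}$.

The symbols $O$ and $o$ refer to $L_1\to\infty$. They may depend on the system and on the $\vartheta_\nu$, but they are uniform over all tuples. \emph{Constants $C$ do not depend on the system.}

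\subsection{Scalar cochains on the flat}
Choose independent random thresholds $L_j^{s_j}$ for $1\leq j<m$, with $s_j$ uniform in $[2,3]$. For $x,x'\in\fa$, let $\delta(x,x')\in\Sigma$ be one plus the number of thresholds below $|x-x'|$. Define
$$\chi_\nu(x)=\exp\big(i\langle\vartheta_\nu,x\rangle/L_{\nu^-}\big),\kern1cm\beta_\nu=\EE[\chi_\nu,f_\nu].$$
Then $\beta_\nu=O(1)$ and $\beta_\nu(\sigma+a)=\chi_\nu(a)\beta_\nu(\sigma)$.

A threshold falls in a given interval $[D/2,2D]$ with probability $o(1)$. Hence, on any given tuple and with probability $1-o(1)$, the map $\delta$ is ultrametric and is unchanged by a given bounded perturbation. Thus $\beta_\nu$ changes by $o(1)$ under bounded perturbations, and by Lemma~\ref{lem:comb}
\begin{equation}\label{eq:dbeta}
d\beta_\nu=-\EE[\chi_\nu,df_\nu]+o(1).
\end{equation}
A comb of diameter at most $L_{\nu^+}^2$ has scales $\leq\nu^+$. If its first scale is $<\nu^-$, then $\chi_\nu(x_0)-\chi_\nu(x_1)=o(1)$. Therefore property~(a) gives
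\begin{equation}\label{eq:sum}
\sum_{\nu:\ \diam\,\sigma\leq L_{\nu^+}^2}|d\beta_\nu(\sigma)|\leq2^{p+1}+o(1).
\end{equation}
Moreover, the left hand side is $o(1)$ unless all mutual distances in $\sigma$ lie in the \emph{window} $[L_1^{1/2},L_m^2]$. Indeed, a closer pair can only be the first pair of a comb.

\medskip
We now add $2r$ variables. If $c,c'$ are alternating functions on disjoint sets, their \emph{join} $c*c'$ is the alternating function on the union which equals $c(\sigma)c'(\sigma')$ on concatenations $(\sigma,\sigma')$, and which vanishes on tuples with the wrong number of entries in each set. One has $d(c*c')=dc*c'\pm c*dc'$.

The finite set $\mathcal R=\bigcup_iW\omega_i$ is symmetric. Split it as $\mathcal R^+\sqcup\mathcal R^-$ by the sign of a generic linear form that is positive on all $\omega_i$, and fix a generic vector $\gamma$ in the dominant chamber. On $r$-tuples in $\mathcal R^\pm$, let $\kappa^\pm$ be the sign of the determinant if $\pm\gamma$ lies in the cone spanned by the tuple, and $0$ otherwise. After radial projection to an affine hyperplane, this is the local degree of an affine simplex at a generic point. Hence $d\kappa^\pm=0$.

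Write $a\in\fa\setminus\{0\}$ as $w\sum c_i\omega_i$ with $c_i\geq0$. Let $\ray(a)=w\omega_i$, where $c_i$ is the largest coefficient and ties are broken by a fixed order. If a root $\alpha$ is positive on $\ray(a)$, it is non-negative on the whole chamber, so $\alpha(a)\geq c_i\geq|a|/C_1$ for a constant $C_1\geq1$. Let $\kappa$ be the pull-back of $\kappa^+*\kappa^-$ under $\ray$. It is a function of $2r$ variables with $d\kappa=0$. When it is non-zero, the rays span $\fa$ as a cone, because that cone contains neighbourhoods of $\gamma$ and $-\gamma$.

Write $L=L_{\nu^+}$ whenever $\nu$ is understood. Let $Q_\nu$ be the ball of radius $2C_1L$ around $0$, and define a function of $n$ variables on $\fa$ by
$$F_\nu=\beta_\nu|_{Q_\nu}*\kappa|_{\fa\setminus Q_\nu},\kern1cm\text{so that}\kern4mm dF_\nu=d\beta_\nu*\kappa.$$
By the above, \emph{if $F_\nu(\sigma)\neq0$, then $0$ is $L$-deep in $\sigma$}.

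The function $a\mapsto F_\nu(\sigma-a)$ is $\overline{\chi_\nu(a)}$ times a step function of size $O(1)$. This step function is supported in the $n$ balls of radius $2C_1L$ around the entries of $\sigma$, and it jumps only along their boundaries and along at most $C$ hyperplanes.

\subsection{A cochain on the group}
For a function $f$ on $\Lambda$, put $\iota_\nu f=\int f(a)\,av_L\,da$. If $\|f\|_1$ and $\|f'\|_1$ are polynomial in $L$, Proposition~\ref{prop:vectors}(ii) gives
\begin{equation}\label{eq:iota}
\langle\iota_\nu f,\iota_\nu f'\rangle=\int_{|h|\leq C}\langle hv_L,v_L\rangle\int f(a+h)\overline{f'(a)}\,da\,dh+o(1).
\end{equation}
In particular $\|\iota_\nu f\|\leq C\|f\|_2+o(1)$. For $\sigma\in\Lambda^n$, define
$$B^0_\nu(\sigma)=L^{-r/2}\,\iota_\nu\big(F_\nu(\sigma-\cdot)\big),\kern8mm B_\nu(\sigma)=\sum_{w\in W}\dot wB^0_\nu(w^{-1}\sigma),\kern8mm B=\sum_\nu B_\nu.$$
Each $B_\nu$ is $N$-equivariant. The description of $F_\nu(\sigma-\cdot)$ has three consequences. First, $B_\nu^0=O(1)$. Second, $B^0_\nu(\sigma)$ changes by $o(1)$ under bounded perturbations of $\sigma$. Third, $z=B_\nu^0(\sigma)$ satisfies
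\begin{equation}\label{eq:eigen}
hz=\chi_\nu(h)z+o(1)\kern1cm\text{for $h\in\Lambda$ with $|h|\leq L_{\nu^+}^{1/2}$.}
\end{equation}
Further, $\|dB^0_\nu(\sigma)\|\leq C\sum|d\beta_\nu(\sigma')|+o(1)$, where $\sigma'$ runs over the subtuples of $\sigma$ with $p+2$ entries and diameter at most $4C_1L$. By~\eqref{eq:sum}, for $L_1$ large,
\begin{equation}\label{eq:dB}
\begin{gathered}
\|dB(\sigma)\|\leq C,\text{ and }dB(\sigma)=o(1)\\
\text{unless some mutual distance in $\sigma$ lies in the window.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:consistent}
If $(g,\sigma)$ and $(g',\sigma')$ are $R$-charts of the same tuple, then $g'B(\sigma')=gB(\sigma)+o(1)$.
\end{lemma}

\begin{proof}
We treat each $B_\nu$ separately. If neither $\sigma$ nor $\sigma'$ has an $L$-deep point, both values are zero. Otherwise, by symmetry, we can write $g'=gu\mathsf n$ as in Lemma~\ref{lem:chart}. Then
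$$g'B_\nu(\sigma')=guB_\nu(\mathsf n\sigma')=guB_\nu(\sigma)+o(1).$$
Now $B_\nu(\sigma)$ is a superposition, of total weight $O(L^{r/2})$, of vectors $t\dot wv_L$ with $\log t$ deep in $\sigma$. By Lemma~\ref{lem:chart}(ii) and the upper bound in Proposition~\ref{prop:vectors}(i), the element $u$ moves each of them by at most $Ce^{-L}$.
\end{proof}

For an $R$-flat tuple with first entry $1$, select the first of its charts in a fixed dense sequence of pairs $(g,\sigma)$. Extend this selection equivariantly, and let $\ti B$ take the value $gB(\sigma)$. We obtain a bounded continuous equivariant $(n-1)$-cochain
$$b=S(\ti B\circ\Pi).$$
By Lemma~\ref{lem:consistent}, on a tuple with any $R$-chart $(g,\sigma)$ we have
\begin{equation}\label{eq:dtilde}
d\ti B=g\,dB(\sigma)+o(1).
\end{equation}
Hence $\|db\|\leq C$ for $L_1$ large.

\subsection{A functional that almost kills coboundaries}
Let $P_\nu$ be the ball of radius $L/4$ in $\Lambda$ and put
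$$z_\nu=L^{r/2}|P_\nu|^{-1}\,\iota_\nu(\overline{\chi_\nu}1_{P_\nu}).$$
This vector has norm at most $C$ and satisfies~\eqref{eq:eigen}. We use repeatedly the following remark:
\begin{itemize}
\item[$(*)$] if two vectors of norm $O(1)$ are eigenvectors of a unitary operator up to $o(1)$, with eigenvalues at distance $\geq1$, then their inner product is $o(1)$.
\end{itemize}
Suppose that $(w,\nu)\neq(w',\mu)$ and $\nu^-\leq\mu^-$. The characters $w\chi_\nu$ and $w'\chi_\mu$ differ by at least $1$ at some $h\in\Lambda$ of size $O(L_{\nu^-})$, and~\eqref{eq:eigen} applies to such $h$ for both indices. Thus
\begin{equation}\label{eq:orth}
\langle z_\nu,z_\mu\rangle=o(1)\kern2mm(\nu\neq\mu),\kern8mm\langle B(\sigma),z_\nu\rangle=\langle B^0_\nu(\sigma),z_\nu\rangle+o(1).
\end{equation}

Choose the following independent uniform random points of $\Lambda$. For $j\in\Sigma$, let $x_j$ lie in the ball of radius $L_j$. For $1\leq i\leq r$, let $a_i^\pm$ lie in the segment $\pm[H_i,2H_i]\,\omega_i$, where $H_i=L_m^{r+2-i}$. Set
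$$x^\tau=(0,x_{\tau_1},x_{\tau_2},\ldots),\kern1cm\Theta=(0,a_1^+,a_1^-)\times\cdots\times(0,a_r^+,a_r^-).$$
Here $\times$ is the shuffle product of chains followed by addition in $\Lambda$. It satisfies the Leibniz rule, and translating one factor translates the product. For a bounded $n$-cochain $c$ on $\Lambda$, define
$$Y(c)=\sum_\nu\sum_\tau y_\nu(\tau)\,\EE\big\langle c(x^\tau\times\Theta),z_\nu\big\rangle.$$
By property~(b), $|Y(c)|\leq C\|c\|$.

\begin{lemma}\label{lem:one}
$Y(S\,db)=\pm1+o(1)$, with a sign depending only on $G$ and $n$.
\end{lemma}

\begin{proof}
Only tuples within distance $2$ of $\Lambda$ are involved, and $\Pi$ fixes them. By~\eqref{eq:dtilde} and~\eqref{eq:orth}, we may therefore replace $S\,db$ by $dB^0_\nu$ in the term of index $\nu$.

Let $|a|\leq L/2$. We evaluate $dF_\nu$ on the translate of $x^\tau\times\Theta$ by $-a$. A vertex of this chain lies in $Q_\nu$ exactly when it involves no $a_i^\pm$. Otherwise its ray is $\pm\omega_i$, where $a_i^\pm$ is the summand of least index. A simplex of the shuffle product is a monotone path of vertices. It contributes only if it first runs through all of $x^\tau$ and then meets $2r$ distinct rays. This forces it to run through the triangles in the order $r,r-1,\ldots,1$. So exactly one simplex contributes, and on it $\kappa=\pm1$. The value is therefore $\pm\overline{\chi_\nu(a)}\,d\beta_\nu(x^\tau)$. By~\eqref{eq:iota} and Proposition~\ref{prop:vectors}(ii),
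$$\langle dB^0_\nu(x^\tau\times\Theta),z_\nu\rangle=\pm d\beta_\nu(x^\tau)+o(1).$$
With probability $1-o(1)$, the tuple $x^\tau$ is a comb with scales $\tau$. Moreover $\EE\chi_\nu(x_{\tau_1})=o(1)$, because $\tau_1>\nu^-$. By~\eqref{eq:dbeta}, $\EE\,d\beta_\nu(x^\tau)=-df_\nu(\tau)+o(1)$. We conclude with property~(b).
\end{proof}

\begin{lemma}\label{lem:small}
For every bounded continuous equivariant $(n-1)$-cochain $b'$, one has $|Y(S\,db')|\leq(C\eps+o(1))\|b'\|$, uniformly in $b'$.
\end{lemma}

\begin{proof}
Let $\|b'\|\leq1$ and $c=Sb'$. Expand $\partial(x^\tau\times\Theta)$ by the Leibniz rule. There are four kinds of terms.

(1) \emph{Faces of $x^\tau$ containing $0$.} Up to sign, they add up to
$$\sum_{\tau'}\EE\Big\langle c(x^{\tau'}\times\Theta),\ \sum_\nu\partial y_\nu(\tau')z_\nu\Big\rangle.$$
This is at most $C\eps+o(1)$ by~\eqref{eq:orth} and property~(c).

(2) \emph{The face of $x^\tau$ omitting $0$.} Choose $h\in\Lambda$ of size $O(L_{\nu^-})$ with $|\chi_\nu(h)-1|\geq1$. Since $\tau_1>\nu^-$, translation by $h$ changes the law of this face by $o(1)$ in total variation. By equivariance, the expected value of $c$ on this term is fixed by $h$ up to $o(1)$. By~$(*)$, its inner product with $z_\nu$ is $o(1)$.

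(3) \emph{The edge $(a_i^+,a_i^-)$ of a triangle.} The same argument applies with $h$ in $\Lambda\cap\RR\omega_i$. Such an $h$ exists because $\langle\vartheta_\nu,\omega_i\rangle\neq0$.

(4) \emph{An edge $(0,a_i^\pm)$.} Put $\alpha=\pm\alpha_i$. This root vanishes on the other triangles. Since $\tau$ lies below $\nu^+$, all vertices $x$ of this term satisfy $\alpha(x)\geq-L/4$. By~\eqref{eq:move}, the elements $u_\alpha(s)$ with $|s|\leq e^{-L/2}$ move these vertices by $o(1)$. As $c$ is equivariant and Lipschitz, they move the value of $c$ by $o(1)$. On the other hand, by Proposition~\ref{prop:vectors}(i), the $u_\alpha$-spectrum of $z_\nu$ lies in $\{|y|\geq e^{3L/4}/C\}$ up to a negligible error. So the average of $u_\alpha(s)z_\nu$ over $|s|\leq e^{-L/2}$ is $o(1)$. Again the inner product is $o(1)$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
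Suppose that $\hb^n(G;V)$ is Hausdorff. By the open mapping theorem, there is $A$ such that every coboundary $c$ in degree $n$ has a primitive of norm at most $A\|c\|$. Apply this to $c=db$, whose norm is at most $C$. Lemmata~\ref{lem:one} and~\ref{lem:small} give $1\leq CA\eps+o(1)$. This is absurd when $\eps$ is small and $L_1$ is large.

For the Hausdorff quotient, we perform the construction infinitely many times. This gives cochains $b_j$ and functionals $Y_j=\pm Y\circ S$ of norm at most $C$. At step $j$ we choose first $\eps$ small and then $L_1$ large, so that the following hold:
\begin{itemize}
\item the window is disjoint from all previous windows, and the errors $o(1)$ in~\eqref{eq:dB} and~\eqref{eq:dtilde} are at most $2^{-j}$;
\item $\|Y_j\circ d\|\leq2^{-j}$ and $|Y_j(db_j)-1|\leq2^{-j}$;
\item $|Y_j(db_i)|\leq2^{-j}$ and $|Y_i(db_j)|\leq2^{-j}$ for all $i<j$.
\end{itemize}
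The first inequality in the last item follows from Lemma~\ref{lem:small}. The second follows from~\eqref{eq:dB}, since $Y_i$ only involves $3$-flat tuples whose diameter is below the new window.

The mutual distances in a chart meet at most $\binom{n+1}2$ windows. Hence the norms of the values of all the $d\ti B_j\circ\Pi$ at any given tuple add up to at most $C$. For $s\in\ell^\infty$, it follows that
$$c_s=\sum_js_j\,db_j=S\Big(\sum_js_j\,d\ti B_j\circ\Pi\Big)$$
is a continuous cocycle of norm at most $C\|s\|_\infty$. For every bounded cochain $b'$, we have $Y_j(c_s+db')-s_j\to0$. Since finitely supported $s$ give coboundaries, we conclude that
$$C^{-1}\limsup_j|s_j|\ \leq\ \|[c_s]\|\ \leq\ C\limsup_j|s_j|.$$
This is the required embedding of $\ell^\infty/c_0$.
\end{proof}

\section{Further considerations}
Lemma~\ref{lem:xi} fails for the minimal orbit of $\SL_d$: a matrix of rank one with zero diagonal has $\xi_{ij}\xi_{ji}=0$. We show that the theorem fails with it.

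\begin{proof}[Proof of Proposition~\ref{prop:minimal}]
Let $q$ be the size of the residue field, with $|\cdot|$ normalised accordingly. Realise $V=L^2(\PP^{d-1}(k))$ as a space of functions on $k^d$ with $f(sv)=|s|^{-d/2}f(v)$. The vertices of the standard apartment form the set $A=\ZZ^d/\ZZ(1,\ldots,1)$, where $x$ corresponds to the norm $\|v\|_x=\max_iq^{-x_i}|v_i|$.

By Monod's flatmate theorem~\cite{M3}, the complex of finite sets of vertices lying in a common apartment has a contraction that is bounded in each degree. Its stabilisers are compact, so its bounded equivariant cochains compute $\hb^\bullet(G;V)$. Restricting to $A$, we obtain the bounded alternating $N$-equivariant cochains $c$ such that $c(\sigma)$ is fixed by the pointwise stabiliser $G_\sigma$. By averaging over $W$, it suffices to prove acyclicity with $T$ in place of $N$.

We first determine $V^{G_\sigma}$. By the assumption on units, the map $f\mapsto f(v)\prod|v_i|^{1/2}$ identifies $V^M$ with $\ell^2(A)$, in the variable $y=(\log_q|v_i|)$. Suitably normalised, the vectors $\varphi_x=\|\cdot\|_x^{-d/2}$ are the translates of $\varphi_0$. The Fourier transform of $\varphi_0$ is
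$$(1-q^{-d/2})\prod_i(1-q^{-1/2}z_i)^{-1}\kern1cm(|z_i|=1,\ z_1\cdots z_d=1),$$
which does not vanish. So the $\varphi_x$ form a Riesz basis of $V^M$.

Put $m_{ij}=\min_{x\in\sigma}(x_i-x_j)$ and $[\sigma]=\{y\in A:y_i-y_j\geq m_{ij}\ \forall i,j\}$. This set is finite, and $G_\sigma$ fixes $\varphi_y$ for $y\in[\sigma]$. Conversely, if $y_i<y_j+m_{ij}$, an elementary matrix in $G_\sigma$ raises $y_i$ to $y_j+m_{ij}$. This process terminates because it preserves $\|v\|_x$ for $x\in\sigma$. Hence a $G_\sigma$-invariant function is determined by its values on $[\sigma]$. It follows that $V^{G_\sigma}$ is spanned by the $\varphi_y$ with $y\in[\sigma]$. In our basis, we are thus dealing with the bounded $\Lambda$-equivariant cochains with $c(\sigma)\in\ell^2([\sigma])$.

For a set $\Psi$ of roots, let $A_\Psi(\sigma)$ be the set of $y\in A$ with $\alpha(y)>\alpha(x)$ for all $\alpha\in\Psi$ and $x\in\sigma$. Let $\mathcal C_\Psi$ be the complex of bounded $\Lambda$-equivariant cochains with $c(\sigma)\in\ell^2(A_\Psi(\sigma))$, the coboundary being followed by restriction. The complement of $[\sigma]$ is the union of the sets $A_{\{\alpha\}}(\sigma)$. By inclusion--exclusion, our complex has the finite resolution
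$$\mathcal C_\varnothing\longrightarrow\bigoplus_{|\Psi|=1}\mathcal C_\Psi\longrightarrow\bigoplus_{|\Psi|=2}\mathcal C_\Psi\longrightarrow\cdots$$
It remains to see that each $\mathcal C_\Psi$ is acyclic. If it is non-zero, the open cone $\{\alpha<0\ \forall\alpha\in\Psi\}$ is non-empty. Choose an invariant mean on $A$ giving it full mass. Averaging $c(x,\sigma)$ weakly over $x$ defines a bounded equivariant contraction. This includes degree zero, where the average is a $\Lambda$-invariant element of $\ell^2(A)$ and therefore vanishes.
\end{proof}

\end{document}
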